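\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\partial}
\let\phi\varphi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The topology of Liouville manifolds]{Metrics with separable
geodesic flow: the degeneracy locus and the topology of Liouville manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Liouville manifold is a Riemannian $n$-manifold with $n$ Poisson
commuting Killing $2$-tensors that have common eigenvectors, so that its
geodesic flow can be integrated by orthogonal separation of variables. We
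prove that every closed Liouville manifold is finitely covered by a product
of standard spheres. In particular a closed simply connected manifold
carries such a structure if and only if it is diffeomorphic to such a
product. No analyticity or non-degeneracy is assumed. This settles, for
orthogonal separation, a classification problem raised by Bolsinov and
Jovanovi\'c following work of Kiyohara. The proof rests on a description of
the locus where the separating coordinates degenerate. The prolonged Killing
equation attaches a flat model to each point of this locus, only two kinds
of singularity occur in the models, and the curved structure is stratified
exactly as its model is.
\end{abstract}

\maketitle

\section{Introduction}

A solution of a natural overdetermined equation need not have constant
algebraic type, and the locus where the type changes often controls the
global geometry. For normal solutions of first BGG equations this locus is
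locally the same as on a homogeneous model \cite{CGH}. Flood and Gover
\cite{FG} showed that, for the metrizability equation of projective
geometry, the comparison with a model survives without normality. In their
method the prolongation of the solution selects the model. A determinant
formed from the solution then turns out to be a defining function for the
degeneracy locus, or up to sign the square of one. Here we carry this
method over to Killing tensors, and use it to find the closed manifolds on
which the geodesic flow can separate.

We regard a Killing $2$-tensor on a smooth connected Riemannian manifold
$(M^n,g)$ as a contravariant tensor, as a quadratic function on $T^*M$, or
as a self-adjoint endomorphism of $TM$. Following Kiyohara \cite{Ki}, a
{\em Liouville structure} is an $n$-dimensional space $\cK$ of Killing
$2$-tensors, containing $H:=g^{-1}$, such that any two elements commute
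both as endomorphisms and for the Poisson bracket. This is the global form
of the separable systems of St\"ackel and Eisenhart \cite{Ei}. At each
point $\cK$ has joint eigenvalues $w\in\cK^*$, which we call {\em weights},
and joint eigenspaces, which we call {\em clusters}. Separating coordinates
exist on the {\em regular set} $M^\circ$, where all clusters are lines. Its
complement $\cD$ is the {\em degeneracy locus}.

Bolsinov and Jovanovi\'c \cite[\S3.1]{BJ} ask for the complete list of
manifolds whose geodesic flows separate by means of linear and quadratic
integrals, and they identify the singularities of the separating
coordinates as the main difficulty. For surfaces the answer is due to
Kolokol'tsov \cite{Ko}; see also \cite{BMF}, and \cite{AB} for singular
points on pseudo-Riemannian surfaces. In higher dimensions the closest
earlier work is Kiyohara's memoir \cite{Ki}. It develops the structure
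theory of {\em proper} Liouville manifolds, those on which no non-zero
element of $\cK$ has vanishing $1$-jet at a point, and classifies the ones
of rank one. Properness already fails for a sphere of revolution. A special
class of Liouville structures comes from solutions of the metrizability
equation with generically simple spectrum \cite{MT}, and for this class
the covering statement below is due to Matveev \cite{Ma}. The general
obstructions to analytic integrability, namely Taimanov's theorem \cite{Ta}
and the recent vanishing theorems for entropy \cite{CJ,LLZ}, restrict the
fundamental group and the homotopy type but do not yield a list. We obtain
the following result.

\begin{theorem}\label{one}
Every closed Liouville manifold has a finite cover diffeomorphic to a
product $S^{n_1}\times\dots\times S^{n_l}$ of standard spheres, with
$n_i\geq1$. Conversely every such product carries a Liouville structure.
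Thus a closed simply connected manifold carries a Liouville structure if
and only if it is diffeomorphic to a product of standard spheres.
\end{theorem}

\noindent Theorem \ref{one} is deduced from Theorem \ref{global}, which
also treats non-compact manifolds. The local input is a normal form that is
valid at every point.

\begin{theorem}\label{two}
Each point $o$ of a Liouville manifold is the centre of a product chart
$U_1\times\dots\times U_p$ whose factors are tangent to the clusters at
$o$. Throughout the chart each $TU_a$ is a sum of clusters, and these
depend only on the point of $U_a$. Each factor is of one of three types.

\noindent(i) A {\em line}: $U_a$ is an interval.

\noindent(ii) A {\em pole}: $U_a$ is a ball in $\R^{k+1}$ with $k\geq1$,
and we write its points as $Y=r\eta$.

\noindent(iii) A {\em focus}: $U_a$ is a ball in $\R\times\R^{k+1}$ with
$k\geq0$, and we write its points as $(t,Y)=(u^2-v^2,\,2uv\,\eta)$.

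\noindent Here $\eta\in S^k$ and $r,u,v\geq0$. Where $Y\neq0$, the clusters
are the coordinate lines of the {\em base coordinates} ($r$, or $u$ and
$v$) together with the clusters of a Liouville structure on the round
sphere $S^k$. In a focus, where $Y=0$ and $t\neq0$, they are $\R\p_t$ and
$\R^{k+1}$.
\end{theorem}

\noindent Theorem \ref{two} combines Proposition \ref{leaves} with Theorem
\ref{normal}. In what follows a {\em chart} always means one of this kind.

\begin{corollary}\label{cor}
No Riemannian metric on $\mathbb{CP}^m$ or $\mathbb{HP}^m$ ($m\geq2$), on
the Cayley plane, on $SU(3)$, or on an exotic sphere admits a Liouville
structure. The fundamental group of a closed Liouville manifold is
virtually abelian.
\end{corollary}

We do not treat non-orthogonal separation, for which the answer is
different, since $\mathbb{CP}^m$ then occurs \cite[Part 2]{Ki}.

The global model for the proof is a sphere with elliptic coordinates. Fix
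$a_0<\dots<a_m$ and let $S^N$ be the unit sphere in
$\bigoplus_{\alpha=0}^m\R^{k_\alpha+1}$. Its points can be written as
\begin{equation}\label{model}
y_\alpha=\left(\frac{\prod_{i=1}^m(a_\alpha-\lambda_i)}
{\prod_{\beta\neq\alpha}(a_\alpha-a_\beta)}\right)^{1/2}\eta_\alpha,
\qquad \lambda_i\in[a_{i-1},a_i],\quad\eta_\alpha\in S^{k_\alpha}.
\end{equation}
The sphere $S^{k_\alpha}$ collapses where $\lambda_\alpha$ or
$\lambda_{\alpha+1}$ equals $a_\alpha$, and there is a focus where both do.
We show that on a simply connected closed Liouville manifold the
coordinates necessarily fall into chains of this kind, and that
\eqref{model} then gives a diffeomorphism onto a product of spheres.

Section \ref{back} reviews separation of variables and proves a splitting
result that holds also on $\cD$. Section \ref{loc} classifies the flat
models and derives the normal form. The global theorems are proved in
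Section \ref{glob}.

\section{Killing Tensors and Separation of Variables}\label{back}

The prolongation of the Killing equation shows that a Killing $2$-tensor on
a connected manifold is determined by its $2$-jet at any one point; see
\cite{GL}. In particular it vanishes if it vanishes on an open set.

\subsection{The regular set}
The material in this subsection is classical \cite{Ei,Ki}.

\begin{lemma}\label{inj}
Let $\mathcal V$ be a space of pointwise commuting Killing $2$-tensors on a
connected Riemannian manifold. On the open dense set where the number of
weights is locally constant, evaluation at a point is injective on
$\mathcal V$. Hence $\dim\mathcal V$ is at most the dimension of the
manifold.
\end{lemma}

\begin{proof}
On that set the clusters form smooth bundles $E_a$. Let $\kappa_a$ be the
eigenvalues of $K\in\mathcal V$. For unit sections $X$ of $E_a$ and $X'$ of
$E_b$, the Killing equation gives
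$X\kappa_b=2(\kappa_a-\kappa_b)\,g(\nabla_{X'}X',X)$. This is a closed
linear system, so if $K$ vanishes at one point then it vanishes nearby.
\end{proof}

So on a Liouville manifold $M^\circ$ is open and dense, and there the
weights $w_1,\dots,w_n$ form a basis of $\cK^*$. Let $e_i$ be unit
eigenvectors, and take $K,K'\in\cK$ equal to $e_i\otimes e_i$ and
$e_j\otimes e_j$ at a given point. There $\{K,K'\}=0$ gives
$g([e_i,e_j],e_l)=0$ for $l\neq i,j$. Thus there are local coordinates
$x_i$ along the clusters. In these the Killing equation for the eigenvalues
$\kappa_j=w_j(K)$ is
\begin{equation}\label{kill}
\p_i\kappa_j=(\kappa_j-\kappa_i)\,\p_i\log g_{jj}.
\end{equation}
Conversely, any two diagonal solutions of \eqref{kill} Poisson commute.

Let $\phi_i\in\cK$ be the element that equals $\p_i\otimes\p_i$ at a given
point. By \eqref{kill} it keeps this form along the hypersurface
$x_i=\text{const}$. So $\phi_i$ is a $\cK$-valued function of $x_i$ alone,
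and
\begin{equation}\label{stackel}
H=\sum_i g^{ii}\phi_i(x_i),\qquad w_j(\phi_i)=\delta_{ij}\,g_{ii}.
\end{equation}
The expressions $\phi_i\,dx_i^2$ do not depend on the choice of
coordinates, and by \eqref{stackel} they determine $g$.

\subsection{Splitting along clusters}

\begin{proposition}\label{leaves}
Let $E$ be a smooth distribution on an open set of a Liouville manifold,
and suppose that at each point it is a sum of clusters. Then locally the
manifold is a product $U'\times U''$ with $E=TU'$ and $E^\perp=TU''$. For
$x\in U'$ let $\cK_x\subset\cK$ consist of the tensors whose
$E^\perp$-block vanishes along $\{x\}\times U''$.

\noindent(i) The $E$-blocks of the elements of $\cK$ form a Liouville
structure on each leaf $U'\times\{y\}$. Restriction maps $\cK_x$
isomorphically onto it, and $\cK_x$ depends continuously on $x$.

\noindent(ii) For $K\in\cK_x$, the contravariant $E$-block of $K$ at
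$(x,y)$ is independent of $y$. The clusters in $E$ at $(x,y)$ are
independent of $y$. If they are lines, then the corresponding $\phi_i$ lie
in $\cK_x$, are independent of $y$, and restrict to the $\phi_i$ of each
leaf.

\noindent Moreover, at any point of $M$ the distinct weights are linearly
independent.
\end{proposition}

\begin{proof}
Both $E$ and $E^\perp$ are involutive on $M^\circ$, and hence everywhere.
By \eqref{kill} and continuity, the restrictions to any leaf are Killing
tensors that commute in both senses. Let $K^E$ denote the $E$-block of the
endomorphism $K$. For $X$ tangent to $U''$ put $S_X=g_E^{-1}\p_Xg_E$. By
\eqref{kill} and density,
\begin{equation}\label{transport}
\p_XK^E=K^ES_X-S_{KX},
\end{equation}
and there is a similar equation with $E$ and $E^\perp$ exchanged.

Suppose that $K^E=0$ on $U'\times\{y\}$ and $K^{E^\perp}=0$ on
$\{x\}\times U''$. Integrating the two equations over a box of size
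$\epsilon$ about $(x,y)$ gives $\sup|K|\leq C\epsilon\sup|K|$, so $K=0$.
Thus $\cK$ injects into the direct sum of its restrictions to the two
leaves. By Lemma \ref{inj} these have dimensions at most $\dim U'$ and
$\dim U''$, so the injection is an isomorphism. This proves (i); $\cK_x$ is
continuous because it is the kernel of a continuous family of linear maps
of constant rank.

For $K\in\cK_x$, equation \eqref{transport} says that $K^Eg_E^{-1}$ is
constant along $\{x\}\times U''$. By (i), these tensors exhaust the
contravariant $E$-blocks of $\cK$ at $(x,y)$. That space of quadratic forms
is therefore independent of $y$, and so is its joint eigenspace
decomposition. If the clusters are lines, $\phi_i$ is the element of
$\cK_x$ whose $E$-block at $x$ is $\p_i\otimes\p_i$. This proves (ii).

Finally, a cluster at a point $o$ extends to a distribution $E$ as above,
by taking the sum of the clusters with nearby weights. By (i) some element
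of $\cK$ equals the orthogonal projection onto $E$ at $o$. Hence the
distinct weights at $o$ are independent.
\end{proof}

\section{The Degeneracy Locus and its Flat Models}\label{loc}

Proposition \ref{leaves} reduces Theorem \ref{two} to the case in which
$n\geq2$ and $T_oM$ is a single cluster. We assume this up to the end of
the proof of Theorem \ref{normal}. Let $w_0$ be the weight at $o$, and put
$\cK_0=\ker w_0$. Let $\cK_1\subset\cK_0$ consist of the tensors with
vanishing $1$-jet at $o$, and put $k=\dim\cK_1$. We use normal coordinates
$x=r\theta$ at $o$.

\begin{lemma}\label{radial}
For $K\in\cK_0$ the vector field $K\p_r$ is tangent to the spheres about
$o$ and independent of $r$. As a vector field on the unit sphere it is
$Z_K(\theta)=(\nabla_\theta K)\theta$. Each $K\in\cK_1$ annihilates $\p_r$
and, as a contravariant tensor, equals its quadratic Taylor polynomial.
\end{lemma}

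\begin{proof}
The integral $K$ vanishes on the geodesics through $o$, so $K(dr,dr)=0$.
Thus $H$ and $K$ are constant on the Lagrangian graph of $dr$. Their
Hamiltonian fields are tangent to this graph and commute, which gives
$[\p_r,K\p_r]=0$. Letting $r\to0$ gives the formula for $Z_K$. If
$K\in\cK_1$ then $Z_K=0$, so $K$ does not involve the momentum $p_r$. The
coefficient of $p_r$ in $\{H,K\}=0$ now gives $\p_rK=0$. So $K$ is
invariant under dilations, and being smooth at $o$ it is quadratic in $x$.
\end{proof}

By the prolongation, each non-zero $K\in\cK_0$ has a leading term of degree
one or two. Rescaling about $o$ shows that these terms, together with the
Euclidean metric, span a Liouville structure $\hat\cK$ on $T_oM$. It is
invariant under dilations, and we call it the {\em model}. Its quadratic
part is $\cK_1$, by Lemma \ref{radial}. The possible models could be read
off from the classification of Kalnins and Miller \cite{KM}, but a direct
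argument is short. We write $\nabla^S$ for the gradient on the unit sphere.

\begin{lemma}\label{flat}
One of the following holds.

\noindent(i) $k=n-1$. In this case write $x=s\eta$, with $\eta\in S^k$.

\noindent(ii) $k=n-2$, and there are a unit vector $e$ and a linear element
$\hat K\in\hat\cK$ with $Z_{\hat K}=\frac12\nabla^S\langle e,\cdot\rangle$.
The eigenvalues of $\hat K$ on the plane spanned by $e$ and $x$ are
$\frac12(-\langle e,x\rangle\pm|x|)$. In this case write $x=te+s\eta$, with
$\eta\in S^k\subset e^\perp$.

\noindent In either case, if $k\geq1$ then the elements of $\cK_1$ are
tensors on $S^k$, independent of $s$ and $t$, and they form a Liouville
structure on the round sphere.
\end{lemma}

\begin{proof}
We work in the model, and put $\rho=|x|$. Choose a regular coordinate box
on which $\p_i\rho\neq0$ for $i\in I$ and $\p_j\rho\equiv0$ for
$j\notin I$. Since $(\p_i\rho)^2=w_0(\phi_i(x_i))$, we have
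$\rho=\sum_{i\in I}\rho_i(x_i)$. Dilations preserve the clusters, so the
Euler field $\rho\nabla\rho$ has the form $\sum_{i\in I}\zeta_i(x_i)\p_i$.
It maps $\rho$ to $\rho$. After adding constants to the $\rho_i$ we may
therefore assume that each is homogeneous of degree one. Taking the
$\rho_i$ as coordinates, we find
\begin{equation}\label{gii}
g^{ii}=\rho_i/\rho,\qquad i\in I.
\end{equation}
For $j\notin I$, dilations preserve $x_j$ and $\p_j$, and hence $\phi_j$.
So $\phi_j\in\cK_1$. Conversely $\cK_1$ annihilates $\nabla\rho$, so it is
killed by the $w_i$ with $i\in I$. Thus the $\phi_j$ with $j\notin I$ span
$\cK_1$, and $|I|=n-k$.

Suppose that $|I|\geq2$, and fix $i\in I$. By \eqref{kill} and \eqref{gii},
the eigenvalues $\kappa_l$ with $l\in I$ satisfy a closed system, and
$\kappa_l=\rho\,\delta_{il}-\rho_i$ is a solution. So these are eigenvalues
of some $K_i\in\hat\cK$, which we may take to be linear. We have
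$K_i\nabla\rho=\rho\nabla\rho_i-\rho_i\nabla\rho$. Hence, on an open set of
the unit sphere,
$$
Z_{K_i}=\nabla^S\rho_i,\qquad|\nabla^S\rho_i|^2=\rho_i-\rho_i^2 .
$$
Write $\rho_i=\frac12(1+\cos d)$ there. Then $|\nabla^Sd|=1$, so the
gradient lines of $d$ are arcs of great circles, and along them
$Z_{K_i}=-\frac12\sin d\;\p_d$. Since $Z_{K_i}$ is polynomial, this formula
persists along the whole of each great circle.

The flow of $Z_{K_i}$ therefore carries a level set of $d$
diffeomorphically onto each of its parallels with $0<d<\pi$. So no focal
point occurs for $0<d<\pi$. On the unit sphere each principal curvature
produces focal points spaced $\pi$ apart, so they all occur at $d=0$. Thus
the parallel at $d=0$ is a single point $e_i$, and
$\rho_i=\frac12(\rho+\langle e_i,x\rangle)$. For $l\neq i$ the gradients of
$\rho_i$ and $\rho_l$ are orthogonal, so
$\langle\theta+e_i,\theta+e_l\rangle=0$ for $\theta$ in an open subset of
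the sphere. This forces $e_l=-e_i$. Hence $|I|=2$, and (ii) holds with
$\hat K=K_i$.

In both cases the coordinate leaves $x_I=\text{const}$ are pieces of the
spheres on which $s$ and $t$ are constant. The $\phi_j$ with $j\notin I$
are tangent to these leaves and independent of $x_I$. On one such leaf
$\sum_{j\notin I}g^{jj}\phi_j=H-\sum_{i\in I}g^{ii}\phi_i$ is a fixed
element of $\cK_1$, and it equals the inverse of the induced metric. The
last assertion follows on the box, and then everywhere because the tensors
are polynomial.
\end{proof}

We write $A\in\cK_1$ for the inverse of the unit round metric on $S^k$,
with $A=0$ if $k=0$.

\begin{theorem}\label{normal}
In case (i) of Lemma \ref{flat} the point $o$ is the centre of a pole, and
in case (ii) it is the centre of a focus. In the latter case each element
of $\cK$ has eigenvalues
\begin{equation}\label{eig}
\alpha+\beta v^2\ \text{ on }\p_u,\qquad\alpha-\beta u^2\ \text{ on }\p_v,
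\end{equation}
where $\alpha,\beta$ are constants, and both vanish precisely on $\cK_1$.
\end{theorem}

\begin{proof}
Suppose that $k\geq1$. By Lemmas \ref{radial} and \ref{flat}, where
$s\neq0$ the image of $A$ is the tangent space of the sphere $S^k$. So this
tangent space is a sum of clusters. By Proposition \ref{leaves} and a
dimension count, they are the clusters of $\cK_1$ on $S^k$. This settles
case (i).

In case (ii) choose $K\in\cK_0$ with leading term $\hat K$. Since $A$
commutes with $K$, its kernel contains $\p_r$ and $K\p_r$. By Lemma
\ref{radial} these span $D:=\langle\p_t,\p_s\rangle$ where $s\neq0$. If
$k\geq1$, the two weights on $D$ annihilate $\cK_1$. Reducing
\eqref{stackel} modulo $\cK_1$ then shows that $g|_D$ and $K|_D$ are
independent of $\eta$.

Let $\Sigma$ be the surface $\{te+s\eta\}$, where now $s\in\R$ and $\eta$
is fixed. In polar coordinates $t=r\cos\vartheta$, $s=r\sin\vartheta$ its
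metric is $dr^2+r^2\mu^2d\vartheta^2$. Here $\mu(t,s)$ is the area density,
which is smooth and positive. We have
$K\p_r=-\frac12\sin\vartheta\,\p_\vartheta$. So, in the orthonormal polar
frame, $K|_\Sigma$ has a zero diagonal entry and off-diagonal entry
$-\frac12s\mu$. Together with Lemma \ref{flat} this gives
\begin{equation}\label{det}
\det K|_\Sigma=-\tfrac14(s\mu)^2,\qquad
\operatorname{tr}K|_\Sigma=-t+O(r^2).
\end{equation}
As in the corank one case of \cite{FG}, the determinant is, up to sign, the
square of a defining function.

If $k\geq1$, then $\mu$ and the trace are even in $s$, and so are smooth
functions of $(t,s^2)$ \cite{Wh}. For all $k$ it follows that
$(-\operatorname{tr}K|_\Sigma,\ \mu s\eta)$ is a smooth coordinate system
near $o$. Denote the eigenvalues of $K|_\Sigma$ by $-u^2\leq0\leq v^2$. By
\eqref{det} this coordinate system is $(u^2-v^2,2uv\,\eta)$. By
\eqref{kill} each eigenvalue is constant along its own eigenline, so the
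eigenlines are the coordinate lines of $u$ and $v$. Since
$\cK=\R H\oplus\R K\oplus\cK_1$, we obtain \eqref{eig}. The elements of
$\cK_1$ vanish where $s=0$, so \eqref{eig} also gives the clusters there.
\end{proof}

This completes the proof of Theorem \ref{two}. By induction on the
dimension, $\cD$ is locally a finite union of submanifolds of codimension
at least two. Hence $M^\circ$ meets every connected open set in a connected
set.

We call a focus with $k=0$ {\em planar}. For a pole or focus with $k\geq1$
we call $S^k$ the {\em fibre sphere}, and we write $J$ for the set of
indices of its $k$ eigenlines. We record what these look like in an
arbitrary chart.

\begin{lemma}\label{asymp}
Consider a factor of a chart that has a fibre sphere.

\noindent(i) At all regular points of the chart, the $\phi_j$ with $j\in J$
span the same subspace $\cK_J\subset\cK$. Throughout the chart its elements
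are the tensors of the Liouville structure on $S^k$. In particular we may
regard $A$ as an element of $\cK_J$.

\noindent(ii) Let $\tau$ be a base coordinate of the factor. As $\tau\to0$
we have $\phi_\tau=-\tau^{-2}B_\tau+O(1)$, where $B_\tau\in\cK_J$ and
$cA\leq B_\tau\leq CA$ on $S^k$ for positive constants $c,C$.
\end{lemma}

\begin{proof}
(i) Apply Proposition \ref{leaves} with $U'$ the given factor. Then
$\phi_j\in\cK_x$, and $\phi_j$ is independent of the base coordinates.
Letting these tend to zero gives $\phi_j\in\cK_{x_0}$, where $x_0$ is the
centre of $U'$. The space $\cK_{x_0}$ restricts isomorphically to the leaf
through $o$, and there the $\phi_j$ span the space called $\cK_1$ above. So
their span is fixed. Since $\phi_j$ depends only on $x_j$, its elements are
tensors on $S^k$.

(ii) Fix regular values of all the other coordinates, and let $i$ be the
index of $\tau$. By \eqref{stackel},
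$$
\phi_\tau=g_{\tau\tau}\Big(H-\sum_{l\notin J,\ l\neq i}g^{ll}\phi_l-B\Big),
\qquad B=\sum_{j\in J}g^{jj}\phi_j .
$$
Reducing \eqref{stackel} modulo $\cK_J$ shows that the $g^{ll}$ with
$l\notin J$ do not depend on $\eta$. So neither does $B\in\cK_J$. Thus $B$
is the inverse of the metric induced on the fibre sphere, which is
comparable to $\tau^2$ times the round metric. As $\tau\to0$,
$g_{\tau\tau}$ has a positive limit and the remaining terms stay bounded.
\end{proof}

\section{Stratifications and Global Structure}\label{glob}

From now on $M$ is complete and every element of $\cK$ is bounded. This
holds on any covering of a closed Liouville manifold.

\subsection{The flat uniformization}
Fix a Euclidean norm on $\cK$. On $M^\circ$ the expression
$g_0=\sum_i|\phi_i|\,dx_i^2$ is a well defined flat metric. Flat branched
structures of this kind are used in \cite{Ko,Ki}. Let $M^f$ be the set of
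points at which every cluster is a line or a planar focus. It is open,
because a two-dimensional cluster is a focus exactly when the eigenlines
around it are non-orientable.

\begin{proposition}\label{unif}
$(M^f,g_0)$ is a complete connected flat orbifold. Hence there is a map
$\Psi:\R^n\to M^f$ identifying $M^f$ with $\R^n/\Gamma$, for a discrete
group $\Gamma$ of isometries. The standard coordinates $x_i$ run along the
clusters, and each $\phi_i$ is a smooth function of $x_i\in\R$ with
$|\phi_i|=1$.
\end{proposition}

\begin{proof}
On a planar focus pass to the branched double cover
$(u,v)\mapsto(u^2-v^2,2uv)$, with $u,v\in\R$. There $\phi_u$ is a smooth,
even, nowhere zero function of $u$, as one sees on a line $v=\text{const}
\neq0$. The same holds for $\phi_v$. So $g_0$ lifts to a smooth flat
metric, and we have an orbifold atlas.

As $\cK$ is bounded, \eqref{stackel} gives $g\leq Cg_0$. So a path in
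$M^\circ$ of finite $g_0$-length converges to a point $o\in M$. If
$o\notin M^f$, then some factor at $o$ has a fibre sphere. Its base
coordinate $\tau$ tends to zero along the path, whereas
$g_0\geq c\,d\tau^2/\tau^2$ by Lemma \ref{asymp}. This is impossible, so
$g_0$ is complete. A complete connected flat orbifold is a quotient of
$\R^n$ by a discrete group of isometries \cite[Chapter 13]{Ra}. The
eigenlines lift to parallel line fields on $\R^n$, and the rest follows.
\end{proof}

\subsection{Fibres and primary coordinates}
Now let $M$ be also simply connected. We will use the following
{\em extension principle}. Suppose that an object is defined on $M^\circ$
by continuation along paths, and that each of its branches is single-valued
on the regular part of each chart. Then the branches form a covering of
$M^\circ$ that extends to a covering of $M$, so each branch is
single-valued on $M^\circ$.

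As a first case, the eigenlines can be labelled $1,\dots,n$ on all of
$M^\circ$. Indeed, this is possible in each chart, by induction on the
dimension applied to the fibre spheres. So $\Gamma$ preserves each
coordinate direction. The weights $w_i$ extend continuously to $M$, and we
identify a cluster with the set of indices that have its weight. The
indices of a pole or focus consist of one or two {\em base indices} and a
set $J$, which we call a {\em fibre} if it is non-empty.

\begin{lemma}\label{fibre}
Let $J$ be a fibre.

\noindent(i) At every point of $M^\circ$ the $\phi_j$ with $j\in J$ span
$\cK_J$. So $w_i$ vanishes on $\cK_J$ for $i\notin J$. An inequality
between elements of $\cK_J$ that holds on the fibre sphere holds on $M$.

\noindent(ii) If a base index of a pole or focus lies in $J$, then all its
indices do.
\end{lemma}

\begin{proof}
(i) By Proposition \ref{unif}, the orbifold $(S^k)^f$ is complete. It sits
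in $M^f$ as a leaf tangent to the directions in $J$, so it lifts to an
entire affine subspace $\R^J\times\{\text{point}\}$ of $\R^n$. This gives a
uniformization $\psi:\R^J\to(S^k)^f$, and shows that $\phi_j(x_j)\in\cK_J$
for all $x_j\in\R$. The coefficients of an element of $\cK_J$ in the basis
$\phi_j(x_j)$ depend only on $x_J$. So the last claim holds on a dense set,
and hence everywhere.

(ii) Let $i\in J$ be the base index, so that $\phi_i$ takes values in
$\cK_J$. If the cluster has fibre $J'$, then by Lemma \ref{asymp} $\phi_i$
accumulates at an element of $\cK_{J'}$ that is definite on the fibre
sphere. This element lies in $\cK_J$, so $J'\subset J$ by (i). If there
were a second base index $j\notin J$, then $w_j$ would vanish identically
on each value of $\phi_i$. By \eqref{eig} so would $w_i$ on the leaf
through the centre, which is absurd.
\end{proof}

Call an index {\em primary} if it lies in no fibre, and let $T$ be the set
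of primary indices. Call a pole or focus primary if its base indices are.
By (ii), a pole or focus that is not primary lies in a fibre, and a maximal
fibre belongs to a primary cluster. So each index outside $T$ lies in the
fibre of a primary cluster. Note also that a cluster contains at most two
primary indices.

Fix $i\in T$. Call $s\in\R$ a {\em wall} if $\Psi$ maps some point with
$x_i=s$ to a planar focus involving $i$. The local group of that focus lies
in $\Gamma$ and reflects $x_i$ in $s$. So $\phi_i$ is invariant under the
group $W_i$ generated by the reflections in the walls. If there is a wall,
then $\phi_i$ is not constant, by \eqref{eig} as in the last proof. Hence
$W_i$ is discrete, and $\R/W_i$ is a line, a half-line or a segment. We
call its boundary points {\em planar endpoints}; they are the images of the
walls.

Next suppose that $i$ is a base index of a cluster with fibre $J$. By Lemma
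\ref{asymp}, as $\tau\to0$ we have $x_i\to\pm\infty$, and the unit vector
$\phi_i$ approaches $\cK_J$ without ever lying in it. So $\phi_i$ is not
periodic, and this gives an infinite end of $\R/W_i$. We add it as a {\em
polar endpoint}. The fibre $J$ is determined by the endpoint, through the
accumulation points of $\phi_i$. Let $Q_i$ be the interval obtained by
adding all polar endpoints, and call its remaining infinite ends {\em
free}. Put $Q=\prod_{i\in T}Q_i$.

\begin{lemma}\label{xi}
The functions $x_i$ modulo $W_i$, for $i\in T$, define a continuous, open
and surjective map $\xi:M\to Q$ with the following properties.

\noindent(i) If $i$ is a base index of a pole or focus at $o$, then
$\xi_i(o)$ is an endpoint. If $\xi_i(o)$ is a polar endpoint, then $i$ is a
base index at $o$ of a cluster with the corresponding fibre.

\noindent(ii) For $i\in T$, the weight $w_i$ depends only on $\xi$.

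\noindent(iii) From a point where $\xi_i$ is interior, one can move along
the $i$-th eigenline to any value in $Q_i$. This keeps the other $\xi_l$
fixed, and preserves equalities among the other weights.
\end{lemma}

\begin{proof}
In any chart $i$ is a line or a base index. The coordinate $x_i$ is
single-valued there, except in a planar focus, where it is determined up to
reflection in a wall. By the extension principle $\xi_i$ is well defined.
Continuity, openness and (i) can be read off in the charts.

Let $\bar\cK$ be the quotient of $\cK$ by the sum of all the $\cK_J$, and
write $\bar\phi_i$ for the image of $\phi_i$. On $M^\circ$ the $w_i$ with
$i\in T$ form the basis of $\bar\cK^*$ dual to the $\bar\phi_i(\xi_i)$, up
to the normalization $w_i(H)=1$. So they, and the $g_{ii}$, depend only on
$\xi$. By continuity and openness we get (ii) on all of $M$.

For any $B\in\cK_J$ with $i\notin J$ we have $g_{ii}=w_i(\phi_i-B)$. So, by
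Lemma \ref{asymp} and the boundedness of $\cK$, the interval $Q_i$ has a
parameter that is finite at its endpoints and in which $g_{ii}$ is bounded
on $M$. By completeness the $i$-th eigenlines can therefore be followed up
to the endpoints. With Proposition \ref{leaves} and continuity this gives
(iii), and surjectivity follows.
\end{proof}

\subsection{Hubs and chains}
We prove the main result, Theorem \ref{global}, by induction on $n$. From
here on we assume it in lower dimensions. It is used only in Lemma
\ref{disjoint}.

Call endpoints $a\in Q_i$ and $b\in Q_j$, with $i\neq j$, {\em partners} if
$w_i=w_j$ at some point where $\xi_i=a$ and $\xi_j=b$. Such a point is a
focus. By Theorem \ref{two} and Lemma \ref{xi}, the equality $w_i=w_j$
holds on an open and closed subset of the face $\{\xi_i=a,\ \xi_j=b\}$ of
$Q$, and so on all of it. Partners are either both planar, or both polar
with the same fibre. Each planar endpoint has a partner.

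\begin{lemma}\label{sign}
For $i\in T$, the function $\chi_i=\bar\phi_i/|\bar\phi_i|$ extends
continuously to $Q_i$. If the primary weights at a point are distinct, then
the $\chi_i(\xi_i)$ form a basis of $\bar\cK$ and $w_i(\chi_i)>0$. If
$a\in Q_i$ and $b\in Q_j$ are partners, then $\chi_i(a)=-\chi_j(b)$.
\end{lemma}

\begin{proof}
Where the primary weights are distinct they form a basis of $\bar\cK^*$, by
Proposition \ref{leaves}. Its normalized dual basis is continuous, and
equals $(\chi_i)$ on $M^\circ$. This applies in particular when just one
$\xi_i$ is an endpoint, and the first two claims follow. By continuity
$w_l(\chi_i)=0$ for $l\neq i$ at all points.

Now take a point with $\xi_i=a$, $\xi_j=b$ and the other $\xi_l$ interior.
There are $|T|-1$ distinct primary weights. They are independent and
annihilate both $\chi_i(a)$ and $\chi_j(b)$, so $\chi_j(b)=\pm\chi_i(a)$.
Let $u$ and $v$ be the base coordinates with indices $i$ and $j$. In
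\eqref{eig} a lift of $\chi_i(a)$ has $\alpha=0$, and it has $\beta>0$
because $w_i(\chi_i)>0$ where $u=0<v$. So $w_j(\chi_i(a))<0$ where
$v=0<u$, while $w_j(\chi_j(b))>0$ there.
\end{proof}

\begin{lemma}\label{disjoint}
The fibres of two polar endpoints are equal or disjoint. If they are equal
and the endpoints have different indices, then the endpoints are partners.
\end{lemma}

\begin{proof}
Suppose that the fibres $J,J'$ of the endpoints $a,a'$ meet. If the indices
differ, take a point at which $\xi$ takes both endpoint values. The two
clusters there intersect and so coincide. Thus $J=J'$, and $a,a'$ are
partners.

Suppose instead that $a,a'\in Q_i$ and, say, $J'\not\subset J$. The fibre
sphere of $a'$ has dimension at least two. By the last statement of Theorem
\ref{global}, one of its clusters contains some $j\in J'\cap J$ and some
$l\in J'\setminus J$. So $w_j=w_l$ at a point of $M$ where $\xi$ is
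interior to $Q$. By Lemma \ref{xi}(iii) the same holds at a point where
$\xi_i=a$. But there the non-primary indices in the cluster of $j$ are
exactly those in $J$, a contradiction.
\end{proof}

A {\em hub} is an equivalence class of endpoints, for the relation
generated by being partners and by having the same fibre. A hub $h$ is
either planar, and then we put $J_h=\varnothing$, or polar with fibre
$J_h$. Let $k_h=|J_h|$, and let $N_h$ be the set of points at which some
$\xi_i$ lies in $h$. The non-empty $J_h$ partition the non-primary indices.

A hub involves at most two indices. Otherwise some endpoint would have
partners with two different indices, and three primary indices would lie in
one cluster at a corner of $Q$. Moreover, any two endpoints of a hub that
have different indices are partners. For a polar hub this is Lemma
\ref{disjoint}. For a planar hub, Lemma \ref{sign} shows that the
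corresponding values of $\chi$ are opposite, so that the primary weights
cannot be distinct at that corner.

Form a graph with vertex set $T$ and one edge for each hub that involves
two indices. Each vertex has degree at most two.

\begin{proposition}\label{chain}
This graph has no cycles. So its components, which we call {\em chains},
are paths.
\end{proposition}

\begin{proof}
Suppose that $1,\dots,m$ is a cycle, with $m\geq2$. Orient the intervals so
that the right endpoint of $Q_i$ is a partner of the left endpoint of
$Q_{i+1}$, with indices modulo $m$. Fix interior values for the other
$\xi_l$. Then $\det(\chi_i)_{i\in T}$ is a continuous function on
$Q_1\times\dots\times Q_m$. By Lemma \ref{sign} it is non-zero in the
interior. It is also non-zero at the corner formed by all the left
endpoints, since these lie in distinct hubs, and likewise at the corner
formed by all the right endpoints. So it has the same sign at these two
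corners. But by Lemma \ref{sign} its values there differ by the factor
$(-1)^m(-1)^{m-1}=-1$.
\end{proof}

\subsection{The map to the model}
We first globalize the angular coordinates. For a line factor meeting a
planar $N_h$, the angular coordinate means the sign of a coordinate that
vanishes on $N_h$.

\begin{lemma}\label{eta}
For each hub $h$ there is a smooth map $\eta_h:M\setminus N_h\to S^{k_h}$.
In any chart centred on $N_h$ it equals the angular coordinate of the
relevant factor, up to an orthogonal transformation. If $k_h\geq1$, then
off $N_h$ the indices in $J_h$ span a sum of clusters $E_h$. The map
$\eta_h$ is constant along $E_h^\perp$, and it maps each leaf of $E_h$ onto
$S^{k_h}$ by a local diffeomorphism. The $\phi_j\,dx_j^2$ with $j\in J_h$
are pulled back by $\eta_h$.
\end{lemma}

\begin{proof}
If $h$ is planar, the charts show that $N_h$ is a closed embedded
hypersurface. Since $M$ is simply connected, there is a locally constant
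sign on its complement that changes across it.

Let $h$ be polar, and write $J=J_h$ and $k=k_h$. Fix one fibre sphere
$S^k$, with its tensor $A$ and uniformization $\psi$. We show that each
branch of $\psi(x_J)$ is single-valued and has the stated form in every
chart. The extension principle then gives $\eta_h$.

Let the centre $o$ lie off $N_h$. A cluster at $o$ that meets $J$ is
contained in $J$. For a primary cluster this follows from Lemma
\ref{disjoint}, and for the others from Lemmas \ref{fibre}(ii) and
\ref{disjoint}. So $E_h$ is a sum of clusters. By Proposition \ref{leaves},
some $B\in\cK_J$ restricts to the inverse metric on the leaf through $o$.
We have $B\leq CA$ on $S^k$, and so on $M$. Hence $A$ is positive definite
on $E_h$ near $o$. Its inverse is a metric on the leaves, constant along
$E_h^\perp$, and $\psi(x_J)$ is a local isometry from it to $S^k$ at
regular points. So the leaves are locally isometric to $S^k$, and each
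branch extends to a local isometry near $o$. As $A$ is bounded and $\xi$ is
constant on the leaves, the leaves are complete for this metric. They
therefore map onto $S^k$.

Now let $o\in N_h$, and let $A'$ be the round tensor of the fibre sphere
$S'$ at $o$. It suffices to show that $A=A'$, since a branch is then an
isometry $S'\to S^k$. If $k=1$, both circles have the same period in the
coordinate $x_J$. Indeed, this period generates the group of translations
in $\Gamma$ along that axis. So $A=A'$.

If $k\geq2$, then as above $A$ is positive definite on $S'$, with inverse
of constant curvature $1$. So $\sqrt A$ and $\sqrt{A'}$ generate commuting
flows on $T^*S'\setminus0$, and in both flows every orbit has least period
$2\pi$. The ratio $\sqrt{A'/A}$ is invariant under these flows. Where it is
maximal or minimal the two flows have a common orbit, and their speeds
differ by this ratio. So its maximum and minimum are both $1$.
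\end{proof}

\begin{theorem}\label{global}
Let $M$ be a complete simply connected Liouville manifold on which the
elements of $\cK$ are bounded. Then $M$ is diffeomorphic to a product with
one factor for each chain. A factor is a Euclidean space if its chain has a
free end, and otherwise it is a standard sphere of dimension at least two.
If $M$ is a sphere, then for each partition of the indices into two
non-empty sets there is a cluster that meets both.
\end{theorem}

\begin{proof}
{\em Step 1: the map.} Number a chain $1,\dots,m$, and let $h_\alpha$ be
the hub joining $\alpha$ to $\alpha+1$, for $1\leq\alpha<m$. There are
three possibilities for the remaining end of $Q_1$.

(a) It lies in a further hub $h_0$, which is polar and involves no other
index.

(b) It lies in the same hub as the other end of $Q_1$. We then mark an
interior point of $Q_1$, put $k_0=0$, and let $\eta_0=\pm1$ on the two
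sides of that point.

(c) It is free. We then put $k_0=0$ and $\eta_0=1$.

\noindent The other end of the chain is treated in the same way. If $m=1$
and both ends lie in one hub, we call that hub $h_1$ and apply (b) once.

Choose $a_0<\dots<a_m$ and functions $\lambda_i:Q_i\to[a_{i-1},a_i]$ with
the value $a_\alpha$ at the endpoints in $h_\alpha$. In the interior they
are to be smooth with non-zero derivative, except that in case (b)
$\lambda_1$ has a non-degenerate minimum $a_0$ at the marked point. In case
(c), $\lambda_1$ tends to $a_0$ at the free end.

Near the endpoints we prescribe the $\lambda_i$ as follows. Fix an interior
point $\xi^0$ of $Q$. For a hub $h_\alpha$ joining $i=\alpha$ to
$j=\alpha+1$, let $\chi\in\bar\cK$ be the common value of $\chi_i$ at the
endpoints of $Q_i$ in this hub. Put
\begin{equation}\label{lam}
\lambda_i=a_\alpha+w_j(\chi),\qquad\lambda_j=a_\alpha+w_i(\chi),
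\end{equation}
where the remaining primary coordinates are held at $\xi^0$. By
\eqref{kill} and Lemma \ref{xi}(ii), these are functions of $\xi_i$ and of
$\xi_j$ respectively. For a hub $h_\alpha$ with a single index $i$, let
$|\lambda_i-a_\alpha|$ be the squared length of the $i$-th eigenline,
measured from the endpoint, again with the remaining coordinates at
$\xi^0$.

Formula \eqref{model}, with $\eta_\alpha=\eta_{h_\alpha}$, now defines a
map from $M$ to a sphere. In case (c) the image lies in the part $y_0>0$,
and similarly at the other end. We take this part, which is diffeomorphic
to a Euclidean space, as the target. Combining all the chains gives a map
$f:M\to X$ to a product of dimension $n$. A one-dimensional factor comes
from a single index with no endpoints, so it is not a circle. Thus $X$ is
simply connected.

\smallskip\noindent{\em Step 2: $f$ is a local diffeomorphism.} On the
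model the $\lambda_i$ are the roots of
$\sum_\alpha|y_\alpha|^2\prod_{\beta\neq\alpha}(\lambda-a_\beta)$. The
coefficients of this polynomial are affine coordinates on the simplex of
the $|y_\alpha|^2$, and factorization into coprime factors is smooth. So
near any point of the model, smooth coordinates are given by the following
functions:
\begin{itemize}
\item $\eta_\alpha$, for each $\alpha$ with $y_\alpha\neq0$;
\item $\lambda_i$, for each root different from all the $a_\alpha$;
\item $|\lambda_i-a_\alpha|^{1/2}\eta_\alpha$, for a simple root
$\lambda_i=a_\alpha$;
\item $\big(\lambda_i+\lambda_j,\
|(\lambda_i-a_\alpha)(\lambda_j-a_\alpha)|^{1/2}\eta_\alpha\big)$, for a
double root $\lambda_i=\lambda_j=a_\alpha$.
\end{itemize}
We must check that these are coordinates on the corresponding factors of a
chart of $M$. For the first kind this is Lemma \ref{eta}. For the second
kind, and at a marked point, it holds by the choice of $\lambda_i$.

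The remaining functions depend only on the factor that contains $i$. So the
property of being coordinates on that factor is unchanged when we move in
the other factors. By Lemma \ref{xi}(iii) we may therefore check it at
points where the primary coordinates outside the hub equal $\xi^0$. At a
focus, \eqref{eig} and \eqref{lam} give $\lambda_i=a_\alpha-\beta u^2$ and
$\lambda_j=a_\alpha+\beta v^2$ with $\beta>0$, and the claim is Theorem
\ref{normal}. The case of a simple root, for a hub with two indices,
follows by moving to a point near a focus. For a hub with one index the
function is $r\eta$, which is the normal coordinate system of a pole.

\smallskip\noindent{\em Step 3: $f$ is a diffeomorphism.} Crossing a wall
in $\R^n$ changes the sign $\eta_h$ of its own hub and of no other. So all
combinations of the planar signs occur at points where $\xi$ is interior.
By Lemma \ref{xi}(iii) we can then reach any value of $\xi$. By Lemma
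\ref{eta} we can adjust each polar $\eta_h$ without changing the other
data. Hence $f$ is onto.

The $\phi_i\,dx_i^2$ are determined by $\xi$ and the $\eta_h$, and they
determine $g$. So the local diffeomorphisms of $M$ that commute with $f$
are isometries, and $g=f^*g'$ for a metric $g'$ on $X$. A local isometry
from a complete manifold to a connected one is a covering. As $X$ is simply
connected, $f$ is a diffeomorphism.

Finally, if $M$ is a sphere then there is only one chain. Its indices and
those of its fibres are all linked by the clusters at the hubs. This gives
the last statement, and completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Let $M$ be closed, and apply Theorem \ref{global} to its universal cover
$\tilde M$. The deck group preserves each element of $\cK$. So it permutes
the indices, and acts on the intervals $Q_i$ by isometries of the
coordinates $x_i$. A subgroup $\pi$ of finite index fixes each index and
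the orientation of each $Q_i$.

If $Q_i$ has an endpoint, then $\pi$ fixes $\xi_i$. For a planar endpoint
this is clear, and for a polar one it holds because $\phi_i$ is not
periodic. Since $\tilde M/\pi$ is compact and $\xi_i$ is onto, $Q_i$ then
has no free end. So each chain gives either a sphere, or a line with
coordinate $x_i$ on which $\pi$ acts by translations. On the spheres $\pi$
fixes the $\lambda_i$, and by Lemma \ref{eta} it acts on each $\eta_h$ by
orthogonal transformations.

Thus $\tilde M/\pi$ is diffeomorphic to a compact quotient of
$\R^k\times\prod S^{n_i}$ by isometries of the standard metric. By Cheeger
and Gromoll \cite[\S9]{CG}, such a quotient has a finite cover
diffeomorphic to $T^k\times\prod S^{n_i}$.

Conversely, elliptic coordinates give a Liouville structure on each round
sphere \cite{KM}, and a Riemannian product of Liouville manifolds is a
Liouville manifold.
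\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The listed manifolds are closed and simply connected, and none is
diffeomorphic to a product of standard spheres. For the projective spaces
this is shown by the cohomology ring. For $SU(3)$ the only candidate is
$S^3\times S^5$, and $\pi_4(SU(3))=0$ excludes it. The last statement is
immediate from Theorem \ref{one}.
\end{proof}

\end{document}
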